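\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\E{\mathbb{E}}
\def\N{\mathbb{N}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\Sp{\mathbb{S}}
\def\U{\mathcal{U}}
\def\NN{\mathcal{N}}
\def\eps{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\area}{area}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title{Universality and fractal exponents for the time of bootstrap percolation}
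\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 60K35; Secondary 60C05, 28A80}
\keywords{Bootstrap percolation, percolation time, universality, Hausdorff dimension}

\begin{document}

\begin{abstract}
In $\U$-bootstrap percolation, each site of the torus $\T_n^d$ is initially infected independently with probability $p$, and the infection spreads according to an arbitrary monotone local rule. We find the exponent of the time $T$ needed to infect every site, for every rule with an unstable direction and in every dimension. With high probability $T=(\log n)^{1/\kappa+o(1)}$, where $\kappa$ is the infimum of the Hausdorff dimensions of the sets all of whose normals are stable directions. This holds for every fixed $p\in(0,1)$ if the rule is critical or supercritical, and for every $p$ above the threshold of exponential decay if it is subcritical. The exponent $\kappa$ need not be an integer. One simple planar rule has $T=\Theta\big((\log n)^{\log 2/\log 3}\big)$, and the closure of the set of all planar exponents is $[1,\log_2 3]\cup\{2\}$.
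\end{abstract}

\maketitle

\section{Introduction}\label{se:intro}

Bootstrap percolation is a cellular automaton that goes back to Chalupa, Leath and Reich \cite{CLR}. In its classical form, the $r$-neighbour model, a site becomes infected once $r$ of its neighbours are infected. We study the general form introduced by Bollob\'as, Smith and Uzzell \cite{BSU}. An \emph{update family} $\U$ is a finite non-empty collection of finite non-empty subsets of $\Z^d\setminus\{0\}$, called \emph{rules}. Given a set $A=A_0$ of initially infected sites in $\Z^d$ or in $\T_n^d=(\Z/n\Z)^d$, let
\[
A_{t+1}=A_t\cup\{z : z+X\subset A_t\text{ for some }X\in\U\}.
\]
Under $\P_p$, sites belong to $A$ independently with probability $p$. We write $q=1-p$.

Van Enter \cite{vE} and Schonmann \cite{Sch} determined when the $r$-neighbour model infects all of $\Z^d$. For general families the answer depends on the \emph{stable set}
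\[
S(\U)=\big\{u\in\Sp^{d-1} : \text{every $X\in\U$ contains some $x$ with $\ip ux\ge0$}\big\}.
\]
The family is \emph{supercritical} if $S(\U)$ misses an open hemisphere, \emph{subcritical} if its intersection with every hemisphere has non-empty interior, and \emph{critical} otherwise. The critical probability on $\T_n^d$ is a negative power of $n$ for supercritical families, a negative power of an iterated logarithm for critical ones, and bounded away from zero for subcritical ones. This universality theorem was proved in \cite{BBPS,BSU} for $d=2$, and by Balister, Bollob\'as, Morris and Smith \cite{BBMS1,BBMS2,BBMS3} in general. If every direction is stable then some finite uninfected set can never be invaded. We exclude this case, and call $\U$ \emph{non-trivial} if $S(\U)\ne\Sp^{d-1}$.

Much less is known about the \emph{percolation time}
\[
T=\min\{t : A_t=\T_n^d\}.
\]
Bollob\'as, Holmgren, Smith and Uzzell \cite{BHSU} found its distribution for the $d$-neighbour model when $p\to1$ fast enough, and their result was extended to the $r$-neighbour model in \cite{BSUr}. Balister, Bollob\'as and Smith \cite{BBS} treated the two-neighbour model in the plane at all densities above the critical one, and Zhu \cite{Zhu} found the order of $T$ for the $d$-neighbour model. Exponential decay of the closely related quantity $\P_p(0\notin A_t)$ was studied in \cite{And,AMS,Sch}, and for arbitrary planar families by Hartarsky \cite{Har}. Such decay gives $T=O(\log n)$, but to our knowledge the true size of $T$ has not been determined for general families, even when $d=2$. The aim of this paper is to prove a universality theorem for $T$.

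Following \cite{BHSU}, we begin with an extremal question: how many uninfected sites are needed to keep the origin uninfected until time $t$? Set
\[
\ex(t)=\ex_\U(t)=\min\big\{|\Z^d\setminus A| : 0\notin A_t\big\},
\qquad \ex^{-1}(\ell)=\min\{t\in\N : \ex(t)\ge\ell\}.
\]
For the $r$-neighbour model the extremal sets are thickened pieces of $(d-r+1)$-dimensional subspaces \cite{BHSU,BSUr}. One might therefore expect $d$ universality classes, one for each dimension of subspace. This is false: for many families the cheapest obstacles are fractals.

\begin{definition}
Let $S\subset\Sp^{d-1}$ be closed. An \emph{$S$-barrier} is a non-empty locally closed set $F\subset\R^d$ with the following property. Whenever an open ball disjoint from $F$ has a point of $F$ on its boundary, the outward unit normal of the ball at that point belongs to $S$. Let
\[
\kappa(S)=\inf\{\dim_H F : F\text{ is an $S$-barrier}\},
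\]
where $\dim_H$ denotes Hausdorff dimension.
\end{definition}

Informally, an infected droplet can meet a barrier only in a direction in which it is unable to grow. Open sets are barriers, so $\kappa(S)\le d$. Let $\tilde p_c$ be the infimum of those $p$ for which $\P_p(0\notin A_t)$, on $\Z^d$, decays exponentially in $t$. Our first main theorem is as follows.

\begin{theorem}\label{th:main}
Let $\U$ be a non-trivial update family in $\Z^d$, and let $\kappa=\kappa(S(\U))$. Then $1\le\kappa\le d$ and $\tilde p_c<1$, and if $\U$ is critical or supercritical then $\tilde p_c=0$. Moreover, the following hold.
\begin{enumerate}
\item If $\tilde p_c<p<1$, then $\P_p(0\notin A_t)=\exp\big(-t^{\kappa+o(1)}\big)$ as $t\to\infty$.
\item If $\liminf p_n>\tilde p_c$ and $\ell_n:=\log n/\log(1/q_n)\to\infty$, then with high probability
\[
T=\Theta\big(\ex^{-1}(\ell_n)\big)=\ell_n^{1/\kappa+o(1)}.
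\]
Up to constant factors, the function $\ex^{-1}$ depends on $\U$ only through $S(\U)$.
\item If $p<\tilde p_c$ is fixed, then $T\ge n^{1/3}$ with high probability.
\end{enumerate}
\end{theorem}

By (iii), the theorem covers every fixed density at which $T$ is polylogarithmic, except possibly $\tilde p_c$ itself. Our second main theorem describes the universality classes in the plane.

\begin{theorem}\label{th:plane}
Let $\U$ be a non-trivial update family in $\Z^2$ with stable set $S$, and let $p_n$ and $\ell_n$ be as in Theorem~\ref{th:main}(ii). The following hold, the statements about $T$ with high probability.
\begin{enumerate}
\item If $S$ contains two opposite directions, then $\kappa=1$ and $T=\Theta(\ell_n)$.
\item If $S$ lies in an open semicircle, then $\kappa=2$ and $T=\Theta(\ell_n^{1/2})$.
\item In every other case $1<\kappa\le\log_23$. If in addition $|S|=3$, then $\kappa=\log_23$ and $T=\Theta\big(\ell_n^{\log2/\log3}\big)$.
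\end{enumerate}
The exponents $\kappa$ of the critical families with four stable directions are dense in $[1,\log_23]$.
\end{theorem}

For example, suppose that a site becomes infected when it is the only uninfected site of some translate of $\{0,e_1,e_2\}$. The stable directions are the three outward normals of this triangle. Hence, for every fixed $p\in(0,1)$, the percolation time has order $(\log n)^{0.6309\ldots}$.

The next theorem gives two situations, in any dimension, in which flat obstacles are optimal.

\begin{theorem}\label{th:flat}
Let $d\ge2$, and let $p_n$ and $\ell_n$ be as in Theorem~\ref{th:main}(ii).
\begin{enumerate}
\item A non-trivial family has $\kappa=1$ if and only if every direction in some hyperplane through the origin is stable. In this case $T=\Theta(\ell_n)$ with high probability.
\item Let $\NN=-\NN\subset\Z^d\setminus\{0\}$ be finite, let $1\le r\le|\NN|/2$, and let $\U$ consist of the $r$-subsets of $\NN$. Then $\kappa$ is the least dimension of a linear subspace $W$ with $|\NN\setminus W|<2r$, and $T=\Theta(\ell_n^{1/\kappa})$ with high probability.
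\end{enumerate}
\end{theorem}

\begin{remark}
The number $\log_23$ is the dimension of the Sierpi\'nski gasket. Eggleston \cite{Egg} proved that no packing of a triangle by oppositely oriented triangles has a residual set of smaller dimension; see \cite{MN} for later work on such questions. We need a version in which the packing changes with time, and we derive it from a sharp inequality for areas, Lemma~\ref{le:triangles}.
\end{remark}

\begin{remark}
For $d=2$, the threshold $\tilde p_c$ was studied in \cite{Har}, where it is shown that it vanishes for families that are not subcritical, and that below it the decay is at best polynomial. For the $r$-neighbour model, the results of \cite{BBS,BHSU,BSUr} are more precise than ours in the ranges where they apply. Our proofs use none of these results.
\end{remark}

The paper is arranged as follows. In Section~\ref{se:rescale} we show that a coarse-grained picture of the process is dominated by the process itself, with time scaled linearly. In Section~\ref{se:extremal} we use this to prove that $\ex(t)=t^{\kappa+o(1)}$, and we then study the value of $\kappa$. In Section~\ref{se:proofs} we deduce the three theorems, apart from the assertion that $\tilde p_c=0$, which is proved in Section~\ref{se:critical}. Section~\ref{se:open} contains some open problems.

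\section{The rescaling method}\label{se:rescale}

The letters $C$ and $c$ denote positive constants which may change from line to line. Unless indicated otherwise, they depend only on the update families involved. We write $B(x,r)$ and $\bar B(x,r)$ for open and closed Euclidean balls, and $B_r=B(0,r)$. Let $\NN=\bigcup_{X\in\U}X$ and $\rho=\sum_{x\in\NN}|x|$. For real $t\ge0$, let $A_t=A_{\lfloor t\rfloor}$ and $H_t=\Z^d\setminus A_t$. Thus
\begin{equation}\label{eq:step}
z\in H_{t+1}\quad\Longrightarrow\quad(z+X)\cap H_t\ne\emptyset\ \text{ for every }X\in\U.
\end{equation}
For $w\in\R^d$, define
\[
h(w)=\max\Big\{0,\ \max_{X\in\U}\,\min_{x\in X}\,\big(-\ip wx\big)\Big\}.
\]
A direction $u$ is stable if and only if $h(u)=0$. If $u$ is unstable, then by \eqref{eq:step} each site of $H_{s+j}$ starts a path of $j$ steps in $H_s$, each step of which lies in $\NN$ and decreases $\ip u\cdot$ by at least $h(u)$. We call this a \emph{$u$-path}.

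A set $K\subset\Z^d$ is \emph{supported in} $V\subset\R^d$ if $(y+X)\cap K\neq\emptyset$ for all $y\in K\cap V$ and $X\in\U$. Let $K(V)$ be the largest set that is supported in $V$ and disjoint from $A\cap V$. It depends only on $A\cap V$, and it shrinks as $V$ grows. It is the set that stays uninfected if we start from $A\cap V$ and allow only sites of $V$ to become infected. Hence, for bounded $V$,
\begin{equation}\label{eq:K}
H_{|V\cap\Z^d|}\subset K(V),\qquad\text{and}\qquad
\big\{y\in K(V) : \bar B(y,\rho t)\subset V\big\}\subset H_t.
\end{equation}

When $\U$ is given, `barrier' means $S(\U)$-barrier. A closed set $F$ is a \emph{barrier in} an open set $\Omega$ if $F\cap\Omega$ is a barrier or is empty. This is a local condition, since a touching ball can be shrunk. It is preserved by translations, dilations and finite unions.

To change the scale of the lattice, we pass to the continuum, dilate, and pass back. Call $\theta\colon\Z^d\to[-\infty,\infty)$ \emph{admissible at $z$} if every $X\in\U$ contains some $x$ with $\theta(z+x)\ge\theta(z)-1$. Call an upper semicontinuous function $\psi\colon\R^d\to[-\infty,\infty)$ a \emph{subsolution at $y$} if $h(\nabla\varphi(y))\le1$ for every smooth $\varphi$ such that $\psi-\varphi$ has a finite local maximum at $y$. This definition, like the sup-convolutions and the penalization used below, is borrowed from the theory of viscosity solutions \cite{CIL}.

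Let $\chi_F$ be $0$ on $F$ and $-\infty$ elsewhere. If $F$ is a barrier in $\Omega$, then $\chi_F$ is a subsolution at each $y\in\Omega$. Indeed, if $\varphi$ has a local minimum on $F$ at $y$ and $\nabla\varphi(y)\ne0$, then a small ball with outward normal in the direction $\nabla\varphi(y)$ touches $F$ at $y$.

With the convention that $\max\emptyset=-\infty$, define
\begin{align*}
\theta^\sharp(y)&=\max\Big\{\theta(z)-\sum_{x\in\NN}a_x : z\in\Z^d,\ a\in[0,1]^\NN,\ y=z+\sum_{x\in\NN}a_xx\Big\}&&(y\in\R^d),\\
\psi^\flat(y)&=\max\Big\{\tfrac12\psi(z)-\sum_{x\in\NN}a_x : z\in\R^d,\ a\in[-1,1]^\NN,\ y=z+\sum_{x\in\NN}a_xx\Big\}&&(y\in\Z^d).
\end{align*}
By compactness the maxima are attained, and $\theta^\sharp$ is upper semicontinuous.

\begin{lemma}\label{le:sharp}
Suppose that $\theta$ is admissible at every site of $\bar B(y,\rho)$ and that $\theta^\sharp(y)$ is finite. Then every $X\in\U$ contains some $x$ such that $\theta^\sharp(y+sx)\ge\theta^\sharp(y)-s$ for all small $s>0$. In particular, $\theta^\sharp$ is a subsolution at $y$.
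\end{lemma}

\begin{proof}
Let $(z,a)$ attain $\theta^\sharp(y)$. If $a_x=1$ for all $x\in X$, choose $x\in X$ with $\theta(z+x)\ge\theta(z)-1$, and replace $z$ by $z+x$ and $a_x$ by $0$. The new pair also attains $\theta^\sharp(y)$. So we may assume that $a_x<1$ for some $x\in X$, and increasing $a_x$ by $s$ proves the first assertion. If $\theta^\sharp-\varphi$ has a local maximum at $y$, then it follows that $-\ip{\nabla\varphi(y)}x\le1$. As $X$ was arbitrary, $h(\nabla\varphi(y))\le1$.
\end{proof}

\begin{lemma}\label{le:flat}
Suppose that $\psi$ is bounded above and is a subsolution at every point of $\bar B(y,\rho+1)$, where $y\in\Z^d$. Then $\psi^\flat$ is admissible at $y$.
\end{lemma}

\begin{proof}
We may assume that $\psi^\flat(y)$ is finite. Fix $X\in\U$. If some pair attaining $\psi^\flat(y)$ has $a_x\le0$ for some $x\in X$, then adding $1$ to $a_x$ shows that $\psi^\flat(y+x)\ge\psi^\flat(y)-1$. Suppose that there is no such pair. For $k\in\N$, let $(z^k,a^k)$ maximize
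\[
\tfrac12\psi(z)-\sum_xa_x-\frac k2\Big|z+\sum_xa_xx-y\Big|^2
\]
over $\R^d\times[-1,1]^\NN$. The maximum is at least $\psi^\flat(y)$, so $z^k+\sum_xa^k_xx\to y$. By upper semicontinuity, every limit point of $(z^k,a^k)$ attains $\psi^\flat(y)$. Thus, for large $k$, we have $|z^k-y|\le\rho+1$ and $a^k_x>0$ for all $x\in X$.

Let $w=k(z^k+\sum_xa_x^kx-y)$. Maximality in $z$ gives $h(2w)\le1$. Since each $a^k_x$ with $x\in X$ may be decreased, maximality in $a$ gives $-1-\ip wx\ge0$ for all $x\in X$. Hence $h(2w)\ge2$, a contradiction.
\end{proof}

The next lemma is our main tool. It allows us to change both the scale and the update family.

\begin{lemma}\label{le:rescale}
Let $\U$ and $\U'$ be update families with $S(\U)\subset S(\U')$. There is a constant $C$ such that the following holds for all $A\subset\Z^d$, $\lambda\ge1$ and $s,t\ge0$. Run the $\U$-process from $A$, and run the $\U'$-process from
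\[
A'=\{y\in\Z^d : \dist(\lambda y,H_s)>C\lambda\}.
\]
If $y\in A'_t$, then every site of $\bar B(\lambda y,\sqrt d\,\lambda)$ belongs to $A_{s+C\lambda(t+1)}$.
\end{lemma}

\begin{proof}
Primes refer to $\U'$. Divide $\R^d$ into finitely many polyhedral cones on each of which both $h$ and $h'$ are linear. Each cone is finitely generated, and $h'$ vanishes wherever $h$ does. Comparing values on the generators, we find $C_0\ge1$ such that $h'\le C_0h$.

Let $\tau(z)$ be the time at which $z$ is infected in the $\U$-process, and let $\theta=\min\{\tau,M\}$, where $M$ is large. Then $\theta$ is admissible everywhere, so $\theta^\sharp$ is a subsolution everywhere. Set
\[
\psi(y)=\frac1{C_0\lambda}\max_{|e|\le\sqrt d}\theta^\sharp\big(\lambda(y+e)\big).
\]
Suppose that $\psi-\varphi$ has a finite local maximum at $y$, and that $e$ attains $\psi(y)$. Then $\xi\mapsto\theta^\sharp(\xi)-C_0\lambda\varphi(\xi/\lambda-e)$ has a local maximum at $\lambda(y+e)$. Therefore $h'(\nabla\varphi(y))\le h(C_0\nabla\varphi(y))\le1$, and $\psi$ is a subsolution for $\U'$. By Lemma~\ref{le:flat}, the function $\psi^\flat$, formed using $\NN'$, is admissible everywhere for $\U'$.

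Now, if $C\ge\rho+\rho'+\sqrt d$, then
\[
\max_{|z-\lambda y|\le\sqrt d\lambda}\frac{\theta(z)}{2C_0\lambda}\ \le\ \psi^\flat(y)\ \le\ |\NN'|+\max_{|z-\lambda y|\le C\lambda}\frac{\theta(z)}{2C_0\lambda}.
\]
The upper bound gives $\psi^\flat\le|\NN'|+s/(2C_0\lambda)$ on $A'$. By admissibility and induction, $\psi^\flat\le|\NN'|+s/(2C_0\lambda)+t$ on $A'_t$. The lower bound now gives $\theta(z)\le s+2C_0\lambda(|\NN'|+t)$ for the sites $z$ in the statement. Let $M\to\infty$.
\end{proof}

It follows that, if we are prepared to wait, then the uninfected set can be approximated by a barrier.

\begin{lemma}\label{le:freeze}
Let $A\subset\Z^d$, $s\ge0$ and $r\ge\lambda\ge1$, and let $B$ be an open ball of radius $r$. There is a closed set $F$ which is a barrier in $B$ and satisfies
\[
H_{s+C\lambda(r/\lambda)^d}\subset F\qquad\text{and}\qquad F\cap B\subset H_s+\bar B_{C\lambda}.
\]
\end{lemma}

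\begin{proof}
Apply Lemma~\ref{le:rescale} with $\U'=\U$. The set $V=\{y : \dist(\lambda y,B)\le(\rho+\sqrt d)\lambda\}$ contains at most $C(r/\lambda)^d$ sites. Let $K$ be the set $K(V)$ for the initial set $A'$, and put
\[
E=K+\Big\{\sum_xa_xx : a\in[0,1]^\NN\Big\},\qquad F=\lambda\big(E+\bar B_{\sqrt d}\big).
\]
The first inclusion follows from \eqref{eq:K} and Lemma~\ref{le:rescale}. The second holds because $K\cap V$ is disjoint from $A'$.

Suppose that a ball disjoint from $F$ touches it at a point of $B$, with outward normal $u$. After a dilation and a translation, we obtain a ball disjoint from $E$ that touches $E$, with normal $u$, at a point $y$ such that $\bar B(y,\rho)\subset V$. The function $\chi_K$ is admissible in $V$, and $\chi_K^\sharp$ is finite exactly on $E$. By Lemma~\ref{le:sharp}, each rule contains some $x$ such that $y+\eps x\in E$ for small $\eps>0$. This forces $\ip ux\ge0$, so $u$ is stable.
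\end{proof}

\section{Extremal results}\label{se:extremal}

Throughout this section $\U$ is non-trivial. When speaking of connected sets of sites, we regard two sites as adjacent if they are within distance $\rho$.

\begin{lemma}\label{le:witness}
If $z\in H_{s+t}$, then $z$ lies in a connected set of $\ex(t)$ sites of $H_s\cap\bar B(z,\rho t)$.
\end{lemma}

\begin{proof}
We may assume that $t$ is an integer. Let $D$ be the set of sites that can be reached from $z$ by a path in $H_s$ with at most $t$ steps, each in $\NN$. Start a new process with only $D$ uninfected. By \eqref{eq:step} and induction on $j\le t$, every site of $H_{s+j}$ that can be reached in at most $t-j$ steps is uninfected at time $j$ in the new process. Taking $j=t$ gives $|D|\ge\ex(t)$.
\end{proof}

\begin{corollary}\label{co:basic}
Let $t\ge1$.
\begin{enumerate}
\item We have $\ex(t)\ge t$. For each $k$ there is $C=C(k)$ such that $\ex(Ct)\ge k\ex(t)$.
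\item If $S(\U)\subset S(\U')$, then $\ex_{\U'}(t)\le\ex_\U(Ct)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Fix an unstable direction $u$. A $u$-path from the origin shows that $\ex(t)\ge t$. If $0\in H_{Ct}$, then a $u$-path in $H_t$ contains $k$ sites at mutual distances greater than $2\rho t$, and we apply Lemma~\ref{le:witness} to each of them. For (ii), Lemma~\ref{le:rescale} with $\lambda=1$ and $s=0$ gives $\ex_{\U'}(t)\le C\ex_\U(Ct)$, and (i) absorbs the first constant.
\end{proof}

\subsection{The exponent}

Here is our main extremal result.

\begin{theorem}\label{th:ex}
Let $\kappa=\kappa(S(\U))$ and $0\le\sigma<\kappa$. There are $C$ and $c_\sigma>0$ such that, for all $t\ge1$,
\[
c_\sigma t^\sigma\le\ex(t)\le Ct^\kappa .
\]
\end{theorem}

The proof of the upper bound does not involve $\sigma$, so together with $\ex(t)\ge t$ it shows that $\kappa\ge1$. Both bounds come from finding trees of nested balls. We say that a set $F$ \emph{$(\sigma,\eta)$-branches} in $B(x,r)$ if, for some $\delta\in[\eta,1/2]$, this ball contains at least $\delta^{-\sigma}$ disjoint open balls of radius $2\delta r$ with centres in $F$.

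\begin{lemma}\label{le:cantor}
Let $F$ be closed and let $B$ be a ball centred in $F$. If $F$ $(\sigma,\eta)$-branches in every ball that is centred in $F$ and contained in $B$, then $\dim_H(F\cap B)\ge\sigma$.
\end{lemma}

\begin{proof}
Give $B$ mass $1$. Repeatedly replace each ball of radius $r$ by the balls of radius $\delta r$ about the centres provided by the hypothesis, dividing its mass equally among them. This defines a probability measure on $F\cap B$, and a ball of radius $r$ in the construction has mass $O(r^\sigma)$. Suppose that a set of small diameter $\eps$ contains a point $y$ of the support. The last ball of the construction that contains $y$ and has radius greater than $\eps$ has radius at most $\eps/\eta$. Its double contains the set and meets no other ball of the same generation. So the set has mass $O(\eps^\sigma)$, and the mass distribution principle applies.
\end{proof}

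Let $\bar\kappa(S)$ be the infimum of the upper box dimensions of bounded $S$-barriers, so that $\kappa(S)\le\bar\kappa(S)$. The following compactness argument is in the spirit of Furstenberg's microsets \cite{Fur}.

\begin{lemma}\label{le:branch}
Let $S\subset\Sp^{d-1}$ be closed and let $0\le\sigma<\bar\kappa(S)$. There is $\eta>0$ with the following property. If $S'$ lies in the $\eta$-neighbourhood of $S$, the closed set $F$ is an $S'$-barrier in $B(x,r)$, and $x\in F$, then $F$ $(\sigma,\eta)$-branches in $B(x,r)$.
\end{lemma}

\begin{proof}
We may take $B(x,r)=B_1$. Suppose that $(S_k,F_k)$ is a counterexample with $\eta=1/k$. Along a subsequence, $F_k\cap\bar B_1$ converges in the Hausdorff metric to a compact set $F\ni0$.

We claim that $F$ is an $S$-barrier in $B_1$. Let a ball disjoint from $F\cap B_1$ touch it at $y$. Shrink the ball towards $y$ until it is small and $y$ is the unique point of $F$ nearest to its centre $z$. If $y_k$ is a point of $F_k$ nearest to $z$, then $y_k\to y$, and the direction of $y_k-z$ is in $S_k$ for large $k$. So the direction of $y-z$ is in $S$, as claimed.

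Thus $F\cap B_{1/2}$ has upper box dimension greater than $\sigma$. For some $\delta<1/10$ it therefore contains at least $\delta^{-\sigma}$ points at mutual distances at least $5\delta$. Nearby points of $F_k$ show that $F_k$ $(\sigma,1/k)$-branches in $B_1$ for large $k$, a contradiction.
\end{proof}

Lemmas~\ref{le:cantor} and~\ref{le:branch} give $\kappa(S')\ge\sigma$ for every $S'$ as above, including $S$ itself. We record the consequences.

\begin{corollary}\label{co:lsc}
We have $\kappa(S)=\bar\kappa(S)$ for every closed $S$, and $\kappa$ is lower semicontinuous in the Hausdorff metric. \qed
\end{corollary}

\begin{proof}[Proof of Theorem~\ref{th:ex}]
We begin with the upper bound. Let the closed set $F$ be a barrier in a ball $B$ centred in $F$, and let $B(x,r)\subset B$ with $x\in F$. Put $R=\rho t+\rho+2$ and $F'=(2R/r)(F-x)$, which is a barrier in $B_{2R}$. Let $K$ be the set of sites at which $\chi_{F'}^\flat$ is finite. Then $0\in K\subset F'+\bar B_\rho$, and $K$ is supported in $\bar B_{\rho t}$ by Lemma~\ref{le:flat}. Applying \eqref{eq:K} and Lemma~\ref{le:witness} with $A=\Z^d\setminus K$, we get $|K\cap\bar B_{\rho t}|\ge\ex(t)$.

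Hence $F'\cap B_R$ contains $N=\lceil c\ex(t)\rceil$ points at mutual distances at least $4$. In other words, $F$ branches in $B(x,r)$, with $\delta=1/(2R)$ and exponent $\log N/\log(2R)$. Lemma~\ref{le:cantor} gives $N\le(2R)^{\dim_H(F\cap B)}$. Every barrier contains a set of the form $F\cap B$, so $\ex(t)\le Ct^\kappa$.

For the lower bound, take $\eta$ from Lemma~\ref{le:branch} and $C\geq 1$ from Lemma~\ref{le:freeze}. Let $r_0=C/\eta$, and let $k$ be large in terms of $\eta$. We claim that
\[
|H_0\cap B(z,r)|\ge(r/r_0)^\sigma\qquad\text{whenever }z\in H_{kr}.
\]
This is trivial if $r\le r_0$. If $r>r_0$, apply Lemma~\ref{le:freeze} with $\lambda=r/r_0$ and $s=kr/2$. We obtain a barrier $F$ in $B(z,r)$ such that $z\in F$ and $F\cap B(z,r)\subset H_{kr/2}+\bar B_{\eta r}$. By Lemma~\ref{le:branch}, for some $\delta\in[\eta,1/2]$ the ball $B(z,r)$ contains at least $\delta^{-\sigma}$ disjoint balls of radius $2\delta r$ centred in $F$. Each of these contains a ball of radius $\delta r$ centred in $H_{kr/2}\subset H_{k\delta r}$. The claim follows by induction on $\lceil\log_2(r/r_0)\rceil$. Now take $z=0$ and $r=t/k$.
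\end{proof}

\subsection{Flat barriers}

When can a subspace be beaten by a fractal? The next lemma gives some answers. Its last part rests on the idea that a connected set which is nowhere close to a line has dimension greater than $1$; compare Bishop and Jones \cite{BJ}.

\begin{lemma}\label{le:subspace}
Let $W$ be a linear subspace of $\R^d$.
\begin{enumerate}
\item If every direction in $W^\perp$ is stable, then $\ex(t)\le Ct^{\dim W}$.
\item If no direction in $W$ is stable, then $\ex(t)\ge ct^{\dim W}$.
\item If $S(\U)$ lies in an open hemisphere, then $\ex(t)\ge ct^d$.
\item If $d\ge2$ and every hyperplane through the origin contains an unstable direction, then $\kappa>1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The set $W$ is a barrier, so this follows from Theorem~\ref{th:ex}.

(ii) We have $h\ge c_0>0$ on the unit sphere of $W$. Let $\pi$ be the orthogonal projection onto $W$, let $0\in H_t$ with $t\in\N$, and let $a\in W$ with $|a|\le c_0t/2$. Suppose that $z\in H_{j+1}$ and $\pi z-a=Ru$, where $|u|=1$ and $R\ge\rho^2/c_0$. The first step of a $u$-path leads to a site $z'\in H_j$ with
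\[
|\pi z'-a|^2\le R^2-2Rc_0+\rho^2\le(R-c_0/2)^2 .
\]
Starting from the origin and iterating, we see that $\pi(H_0)$ comes within distance $\rho^2/c_0$ of every such $a$. Hence $|H_0|\ge ct^{\dim W}$.

(iii) Choose linearly independent $x_1,\dots,x_d\in\Z^d$ whose directions are close to the centre of the hemisphere, and let $\U'=\{\{x_1\},\dots,\{x_d\}\}$. Then $S(\U)\subset S(\U')$. If the origin is uninfected at time $t$ under $\U'$, then every sum of at most $t$ of the $x_i$, with repetition, is initially uninfected. Now apply Corollary~\ref{co:basic}(ii).

(iv) By compactness, there is $c_0>0$ such that every hyperplane through the origin contains a direction $w$ with $h(w)\ge c_0$. Suppose that $\kappa=1$. By Theorem~\ref{th:ex}, for each $t\in\N$ there is an initial set with $0\in H_{2t}$ and $|H_0|\le Ct$. Let $\mu_t$ put mass $1/t$ at $y/t$ for each $y\in H_0$. Fix an unstable direction $u$, and let $\gamma_t\colon[0,1]\to\R^d$ be a $u$-path of $t$ steps in $H_t$ from the origin, scaled by $1/t$ and interpolated linearly. Along a subsequence, $\mu_t$ converges vaguely to a finite measure $\mu$, and $\gamma_t$ converges uniformly to a curve $\gamma$ with
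\[
h(u)|s-s'|\le|\gamma(s)-\gamma(s')|\le\rho|s-s'|.
\]

Let $\gamma$ be differentiable at $s$, and choose a direction $w\perp\gamma'(s)$ with $h(w)\ge c_0$. Follow a $w$-path in $H_0$ from the $\lfloor st\rfloor$th site of the $u$-path. For $r<1/2$, the sites with indices between $rt$ and $2rt$ show that $\mu(Y)\ge r$, where
\[
Y=\big\{y\in\bar B(\gamma(s),2\rho r) : \ip w{y-\gamma(s)}\le-c_0r\big\}.
\]
Points $y$ of $\gamma$ in this ball satisfy $\ip w{y-\gamma(s)}=o(r)$. So for small $r$ the set $Y$ lies in $N_r=\{y : 0<\dist(y,\gamma)\le2\rho r\}$. Any given point belongs to $\bar B(\gamma(s),2\rho r)$ only for a set of $s$ of measure $O(r)$. Since $\gamma$ is differentiable almost everywhere, Fatou's lemma gives
\[
1\le\liminf_{r\to0}\frac1r\int_0^1\mu\big(N_r\cap\bar B(\gamma(s),2\rho r)\big)\,ds\le C\liminf_{r\to0}\mu(N_r).
\]
But the sets $N_r$ decrease to the empty set, so the right-hand side is zero.
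\end{proof}

\subsection{Polygonal barriers}

In this subsection $d=2$ and $S$ is finite. An \emph{$S$-polygon} is a bounded open convex polygon whose sides have outward normals in $S$. The complement of a union of disjoint $S$-polygons is an $S$-barrier, because a disc inside a polygon can touch its boundary only tangentially. We start with a converse.

\begin{lemma}\label{le:polygons}
Let $\Omega$ be bounded, open and convex, and let $F$ be an $S$-barrier in $\Omega$. Then each component $O$ of $\Omega\setminus F$ has the form $\{y\in\Omega : \ip uy<b_u\text{ for all }u\in S\}$.
\end{lemma}

\begin{proof}
First we show that $O$ is convex. As $O$ is polygonally connected, it suffices to show that if $O$ contains the segments $[a,b]$ and $[b,c]$, then it contains $[a,c]$. Suppose not, so that $[a,c]$ meets $F$. Prolong the two segments slightly beyond $a$ and $c$, staying in $O$, and let $D$ be the closed triangle that they span. The compact set $F\cap D$ avoids the two sides through $b$, and contains a point that is not on the third side. So, for every direction $w$ close to the outward normal of the third side, the minimum of $\ip w\cdot$ on $F\cap D$ is attained in the interior of $D$. All such $w$ belong to $S$, which is impossible.

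Now let $b_u=\sup_{y\in O}\ip uy$, and let $P\supset O$ be the set in the statement. If $P\neq O$, then $P$ contains a boundary point of $O$. Take $z\in O$ very close to this point, and let $y$ be a point of $F$ nearest to $z$. Then $y\in P$, and the direction $u$ of $y-z$ is in $S$. The disc $B(z,|y-z|)$ lies in the convex set $O$, which does not contain $y$, so $b_u=\ip uy$. This contradicts $y\in P$.
\end{proof}

Suppose now that $S$ consists of the three outward normals of an open triangle $\Delta$. We may assume that $\Delta$ has area $1$ and contains the origin. For $E,\Omega\subset\R^2$, let
\begin{align*}
a(E,r)&=\area\{y : y+r\Delta\text{ meets }E\},\\
a_\Omega(E,r)&=\area\{y : y+r\Delta\text{ meets $E$ and lies in }\Omega\}.
\end{align*}
The next lemma says, roughly, that halving the scale at least triples the number of triangles needed to cover a barrier. We prove it by lifting triangles to cubes, a device that also appears in the theory of contact representations of planar graphs \cite{FF}.

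\begin{lemma}\label{le:triangles}
Let $\Omega$ be a translate of $L\Delta$, let $F$ be an $S$-barrier in $\Omega$, and let $0<r\le L/2$. Then $3a_\Omega(F,2r)\le4a_\Omega(F,r)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{le:polygons}, the components of $\Omega\setminus F$ are translates of triangles $s_k\Delta$. Hence $a_\Omega(F,r)=(L-r)^2-\sum_k(s_k-r)_+^2$, and similarly for $2r$. So we must show that
\begin{equation}\label{eq:g}
\sum_kg(s_k)\le g(L),\qquad\text{where }\ g(s)=4(s-r)_+^2-3(s-2r)_+^2 .
\end{equation}
Identify the plane affinely with $\{\xi\in\R^3 : \xi_1+\xi_2+\xi_3=0\}$, in such a way that the translates of $s\Delta$ are the sets $\{\xi : \xi_i>b_i\text{ for }i=1,2,3\}$ with $b_1+b_2+b_3=-s$. To such a triangle assign the cube $\prod_i(b_i,b_i+s)$. Since $b_1+s=-b_2-b_3$, and likewise for the other coordinates, nested triangles have nested cubes.

Disjoint triangles have disjoint cubes. Indeed, if the triangles given by $b$ and $b'$ are disjoint, then $\sum_i\max\{b_i,b_i'\}\ge0$. By symmetry we may assume that $b'_2\le b_2$ and $b_3'\le b_3$, and then $b_1'\ge-b_2-b_3=b_1+s$.

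Finally, cut each cube by the plane $\xi_1+\xi_2+\xi_3=2r$. In the coordinates $\zeta_i=b_i+s-\xi_i$, the section is $\{\zeta\in(0,s)^3 : \sum_i\zeta_i=2s-2r\}$. This is a triangle of size $(2s-2r)_+$ from which three disjoint corners of size $(s-2r)_+$ have been removed. Its area is therefore a fixed multiple of $g(s)$, and \eqref{eq:g} follows.
\end{proof}

\begin{theorem}\label{th:three}
If $S(\U)$ is the set of outward normals of a triangle, then $\ex(t)=\Theta(t^{\log_23})$.
\end{theorem}

\begin{proof}
Take a Sierpi\'nski gasket whose holes are positive homothets of $\Delta$, and delete its outer boundary. The result is a barrier of dimension $\log_23$, so the upper bound follows from Theorem~\ref{th:ex}.

For the lower bound we apply Lemma~\ref{le:triangles} at every scale, with an accuracy chosen so that both the errors and the waiting times can be summed. Let $C_1$ be a large constant, let $k\ge3$ and $r\ge C_1k$, and put $L=kr$ and $\lambda=r/(C_1k)$. Apply Lemma~\ref{le:freeze} to a ball of radius $CL$ containing $\Omega=z+L\Delta$. With Lemma~\ref{le:triangles}, this gives
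\[
3a_\Omega\big(H_{s+Ck^3r},2r\big)\le4a_\Omega\big(H_s+\bar B_{C\lambda},r\big).
\]
Integrate over $z$, using the identity $\int a_{z+L\Delta}(E,r)\,dz=(L-r)^2a(E,r)$. If $C_1$ is large enough then $\bar B_{C\lambda}\subset(r/k)\Delta$, and so we obtain
\begin{equation}\label{eq:double}
a\big(H_{s+Ck^3r},2r\big)\le\frac43\Big(\frac{k-1}{k-2}\Big)^2a\big(H_s,(1+1/k)r\big).
\end{equation}

Given $J\in\N$, let $k_j=3\cdot2^{\min\{j,J-j\}/4}$ for $0\le j<J$. Let $R_0$ be a large constant, and let $R_{j+1}=2R_j/(1+1/k_j)$. The sum $\sum_j1/k_j$ is bounded independently of $J$, so $c2^jR_0\le R_j\le2^jR_0$. In particular, we may apply \eqref{eq:double} with $k=k_j$ and $r=R_{j+1}/2$ for each $j$ in turn. The total time used is
\[
C\sum_{j<J}k_j^3R_{j+1}\le C\sum_{j<J}2^{3(J-j)/4}\,2^j\le C2^J,
\]
and the product of the factors $(k_j-1)^2/(k_j-2)^2$ is bounded. Thus, if $0\in H_{C2^J}$, then
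\[
c4^J\le R_J^2\le a\big(H_{C2^J},R_J\big)\le C(4/3)^Ja(H_0,R_0)\le C(4/3)^J|H_0| .
\]
Hence $\ex(C2^J)\ge c3^J$.
\end{proof}

To obtain intermediate exponents, we show that $\kappa$ varies continuously with $S$. The idea is that an upper bound on $\kappa$ can be certified by finitely many polygons, which can then be perturbed.

\begin{lemma}\label{le:subst}
Let $Q$ be an open parallelogram and let $1<\sigma<2$. There is $\eps>0$ such that the following holds for every finite $S$ and every $\delta\in(0,1)$. If $Q$ contains disjoint $S$-polygons $P_1,\dots,P_m$, each of perimeter greater than $\delta$, such that
\[
1+\sum_i\per(P_i)<\eps\delta^{1-\sigma}\qquad\text{and}\qquad\area\Big(Q\setminus\bigcup_iP_i\Big)<\eps\delta^{2-\sigma},
\]
then $\kappa(S)\le\sigma$.
\end{lemma}

\begin{proof}
In this proof constants depend on $Q$ and $\sigma$. A \emph{cell} is a copy of $\bar Q$, with some ratio $\beta=2^{-j}$, obtained by repeatedly quartering $\bar Q$. The open set $E=Q\setminus\bigcup_i\bar P_i$ is tiled by the maximal cells that it contains. We bound the sum of $\beta^\sigma$ over these cells.

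The cells with $\beta\ge\delta$ contribute at most $\delta^{\sigma-2}\sum\beta^2\le C\eps$. A maximal cell of ratio $\beta<\delta$ lies within distance $C\beta$ of $\partial Q\cup\bigcup_i\partial P_i$. By comparing areas, there are at most $C\eps\delta^{1-\sigma}/\beta$ such cells. Summing over dyadic $\beta<\delta$, these too contribute at most $C\eps$. So $\sum\beta^\sigma\le1/2$ if $\eps$ is small.

Tile the plane with translates of $\bar Q$, and place the polygons $P_i$ in each tile. Then place a scaled copy of the same configuration in each maximal cell, and continue for ever. The complement of all these polygons is an $S$-barrier. For every $j$ it is covered, apart from countably many segments, by the cells of generation $j$. Within one tile, the sum of $\beta^\sigma$ over these cells is at most $2^{-j}$. Hence the barrier has dimension at most $\sigma$.
\end{proof}

\begin{lemma}\label{le:cont}
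As a function on the non-empty finite subsets of $\Sp^1$ with the Hausdorff metric, $\kappa$ is continuous at $\{\pm e_1,\pm e_2\}$. It is also continuous at every $S$ that contains no two opposite directions and has $\kappa(S)<2$.
\end{lemma}

\begin{proof}
Every finite $S$ lies in the stable set of a non-trivial family with one rule, so $\kappa(S)\ge1$. Let $\kappa(S)<\sigma<2$. By Corollary~\ref{co:lsc}, we need only show that $\kappa(S')\le\sigma$ for all $S'$ near $S$. It suffices to verify the hypotheses of Lemma~\ref{le:subst} for $S$. Indeed, they are strict inequalities, and if $S'$ is near $S$ then each $P_i$ contains an $S'$-polygon with almost the same area and perimeter.

If $S=\{\pm e_1,\pm e_2\}$, then $\kappa(S)=1$, and we take $P_1=Q=(0,1)^2$ and $\delta$ small.

In the other case, let $\kappa(S)<\sigma'<\sigma$. By Corollary~\ref{co:lsc}, there is an $S$-barrier $F$ in a disc $\Omega$ such that $F\cap\Omega$ is non-empty and has upper box dimension less than $\sigma'$. We claim that $F\cap\Omega$ contains two non-parallel segments. Otherwise, all the sides in $\Omega$ of the components of $\Omega\setminus F$ are parallel. As $S$ contains no opposite directions, they all have the same outward normal $u$. By Lemma~\ref{le:polygons}, each component then has the form $\{y\in\Omega : \ip uy<b\}$, so there is only one component. It is dense in $\Omega$, and hence equal to $\Omega$, which is absurd.

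Let $Q$ be a very small parallelogram with sides parallel to these two segments. For each side of $Q$, translate $F$ so that the midpoint of the corresponding segment moves to the midpoint of that side. The union $F'$ of the four translates contains $\partial Q$, and is an $S$-barrier in a disc containing $\bar Q$. By Lemma~\ref{le:polygons}, the components of $Q\setminus F'$ are $S$-polygons. Let $P_1,\dots,P_m$ be those that contain a disc of radius $\delta$.

The $\delta$-neighbourhood of $F'\cap\bar Q$ has area $O(\delta^{2-\sigma'})$. It contains $Q\setminus\bigcup_iP_i$, and also the points of each $P_i$ within distance $\delta$ of $\partial P_i$. For $0<s<\delta$, the convex set of points of $P_i$ at distance at least $s$ from $\partial P_i$ contains a translate of $(1-s/\delta)P_i$, so its perimeter is at least $(1-s/\delta)\per(P_i)$. Integrating over $s$, we see that the neighbourhood meets $P_i$ in area at least $\delta\per(P_i)/2$. Hence $\sum_i\per(P_i)=O(\delta^{1-\sigma'})$, and the hypotheses of Lemma~\ref{le:subst} hold when $\delta$ is small.
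\end{proof}

\section{Proofs of main results}\label{se:proofs}

We now turn the extremal results into probabilistic ones. When $p$ is close to $1$, it is enough to count connected sets. For other $p$, we first use Lemma~\ref{le:rescale} to pass to a scale at which the density is close to $1$. Say that $\U$ \emph{fills locally} at density $p$ if
\[
\liminf_{L\to\infty}\P_p\big(K(B_{2L})\cap B_L\ne\emptyset\big)=0.
\]

\begin{lemma}\label{le:tail}
Let $\U$ be non-trivial.
\begin{enumerate}
\item For all $p$ and $t$, we have $q^{\ex(t)}\le\P_p(0\notin A_t)\le(Cq)^{\ex(t)}$.
\item If $\U$ fills locally at density $p$, then $\P_p(0\notin A_t)\le e^{-\ex(ct)}$ for some $c=c(p)>0$ and all large $t$.
\item If it does not, then $\P_p(0\notin A_t)\ge ct^{-d}$ for some $c=c(p)>0$ and all large $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The lower bound is the probability that a fixed extremal set is uninfected. The upper bound follows from Lemma~\ref{le:witness}, since at most $C^m$ connected sets of size $m$ contain the origin.

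(ii) Let $\eps>0$ be small, and choose a large $L$ with $\P_p(K(B_{2L})\cap B_L\ne\emptyset)\le\eps$. With $C$ as in Lemma~\ref{le:rescale} for $\U'=\U$, let $\lambda=\lfloor L/2C\rfloor$ and $s=|B_{2L}\cap\Z^d|$. Call $y\in\Z^d$ \emph{bad} if $K(B(\lambda y,2L))$ meets $B(\lambda y,L)$. Each site is bad with probability at most $\eps$, and the range of dependence of these events is bounded independently of $L$. By \eqref{eq:K}, every site outside the set $A'$ of Lemma~\ref{le:rescale} is bad.

If $0\in H_{s+C\lambda(t+1)}$, then $0\notin A'_t$. By Lemma~\ref{le:witness}, the origin then lies in a connected set of $\ex(t)$ bad sites. This has probability at most $(C\eps^c)^{\ex(t)}$, which is at most $e^{-\ex(t)}$ if $\eps$ is small enough.

(iii) Let $L=\rho t$. By \eqref{eq:K}, we have $\P_p(K(B_{2L})\cap B_L\ne\emptyset)\le Ct^d\,\P_p(0\notin A_t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
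We have already seen that $1\le\kappa\le d$. Since $\ex(t)\ge t$, Lemma~\ref{le:tail} shows that $\tilde p_c<1$, that $\U$ fills locally when $p>\tilde p_c$, and that it does not when $p<\tilde p_c$. The assertion that $\tilde p_c=0$ for critical and supercritical families is thus Theorem~\ref{th:local} below. Part (i) follows from Lemma~\ref{le:tail} and Theorem~\ref{th:ex}.

For (ii), fix $p_0$ with $\tilde p_c<p_0<\liminf p_n$. We claim that there is $c=c(p_0)>0$ such that
\begin{equation}\label{eq:uniform}
q^{\ex(t)}\le\P_p(0\notin A_t)\le q^{c\ex(ct)}
\end{equation}
for all $p\in[p_0,1)$ and $t\ge1/c$. If $q$ is below a small constant, then this is Lemma~\ref{le:tail}(i). Otherwise it follows from monotonicity in $p$ and Lemma~\ref{le:tail}(ii), applied at $p_0$.

By Corollary~\ref{co:basic}(i), multiplying $\ell$ by a constant changes $\ex^{-1}(\ell)$ by at most a constant factor. Also $\ex^{-1}(\ell_n)=O(\log n)$, so for the times $t$ used below the state of a site at time $t$ has the same law on $\T_n^d$ as on $\Z^d$. If $t=C\ex^{-1}(\ell_n)$ with $C$ large, then \eqref{eq:uniform} gives
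\[
\P_{p_n}(T>t)\le n^dq_n^{(d+1)\ell_n}=1/n .
\]
If instead $t=\ex^{-1}(\ell_n/2)-1$, then each site is uninfected at time $t$ with probability at least $q_n^{\ell_n/2}=n^{-1/2}$. These events are independent for sites at mutual distances greater than $2\rho t$, and we can choose at least $cn/\log n$ such sites. So $T>t$ with high probability. The remaining assertions of (ii) follow from Theorem~\ref{th:ex} and Corollary~\ref{co:basic}(ii).

For (iii), let $t=n^{1/3}$. There are $cn^{2d/3}$ sites whose states at time $t$ are independent. By Lemma~\ref{le:tail}(iii), each is uninfected with probability at least $cn^{-d/3}$, so with high probability one of them is uninfected.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:flat}]
Part (i) follows from Theorem~\ref{th:main}, the bound $\ex(t)\ge t$, and parts (i) and (iv) of Lemma~\ref{le:subspace}.

In (ii), let $k$ be the least dimension in the statement, and note that $k\ge1$. By symmetry of $\NN$, a direction $u$ is stable if and only if $|\NN\setminus u^\perp|<2r$. So $S(\U)$ consists of the directions in the subspaces $W^\perp$, where $W$ is spanned by a subset of $\NN$ and $|\NN\setminus W|<2r$. There are finitely many of these subspaces, and the largest has dimension $d-k$. A generic subspace of dimension $k$ meets each of them only at the origin. By parts (i) and (ii) of Lemma~\ref{le:subspace}, we have $\ex(t)=\Theta(t^k)$.
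\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:plane}]
Part (i), and the inequality $\kappa>1$ in (iii), are the case $d=2$ of Theorem~\ref{th:flat}(i). Part (ii) follows from Lemma~\ref{le:subspace}(iii).

In case (iii) the convex hull of $S$ contains the origin. By Carath\'eodory's theorem, so does the convex hull of at most three directions of $S$. As no two are opposite, they are the outward normals of a triangle. The gasket described in the proof of Theorem~\ref{th:three} is then an $S$-barrier, so $\kappa(S)\le\log_23$. This argument applies to any closed set $S$, whether or not it is a stable set. The statement for $|S|=3$ follows from Theorem~\ref{th:three}.

It remains to prove that the exponents are dense. Call a direction \emph{rational} if it is a multiple of an integer vector. Let $S$ be a finite set of rational directions, the gaps between which are all less than $\pi$. For consecutive $u,u'\in S$, choose $x,x'\in\Z^2$ with $\ip ux=\ip{u'}{x'}=0$ and $\ip{u'}x,\ip u{x'}<0$. The rule $\{x,x'\}$ makes precisely the open arc between $u$ and $u'$ unstable. So $S$ is the stable set of a critical family.

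Now consider the set of directions with arguments $\pm\alpha$ and $\pm\beta$, as $(\alpha,\beta)$ moves linearly from $(\pi/3,\pi)$ to $(\pi/4,3\pi/4)$. The gaps are always less than $\pi$, and no two directions are opposite until the end, when the set is a rotation of $\{\pm e_1,\pm e_2\}$. By Lemma~\ref{le:cont} and the invariance of $\kappa$ under rotations, $\kappa$ is continuous at each of these sets. It equals $1$ at the end. At the start it equals $\log_23$, as we see by approximating with rational triples and applying Theorems~\ref{th:ex} and~\ref{th:three}. So $\kappa$ takes every value in $(1,\log_23)$ at some intermediate set of four directions. Approximating these by rational directions completes the proof.
\end{proof}

\section{Critical and supercritical models}\label{se:critical}

Only one step of the proof of Theorem~\ref{th:main} is still missing.

\begin{theorem}\label{th:local}
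If $\U$ is not subcritical, then it fills locally at every density $p>0$.
\end{theorem}

In particular, $\Z^d$ is almost surely infected for every $p>0$. This was first proved in \cite{BBMS1}, in a much stronger quantitative form; we need a local statement, and give a short direct proof. We use induction on the dimension, through the processes induced on hyperplanes. This idea is due to Schonmann \cite{Sch}, and was developed for general families in \cite{BBMS1}. The plan of first treating each direction in a closed hemisphere separately follows Hartarsky's work in the plane \cite{Har}.

Fix $p>0$, on which constants may now depend, and assume Theorem~\ref{th:local} in all dimensions less than $d$. Choose a direction $v$ such that $S(\U)$ has no interior point in $\{u : \ip uv>0\}$. We first show that, on large scales, every direction in a slightly larger cap behaves as though it were unstable.

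\begin{lemma}\label{le:descent}
There are $\delta\in(0,1)$, constants $c_1,M>0$, and increasing events $G(y,m)$ for $y\in\Z^d$ and $m\in\N$, such that $G(y,m)$ is the translate of $G(0,m)$ by $y$, such that $\P_p(G(y,m))\ge1-Ce^{-m}$, and such that the following holds on $G(y,m)$. If $y\in K(V)$ and $\bar B(y,Mm)\subset V$, then for every direction $u$ with $\ip uv\ge-\delta$ there is a site $y+w\in K(V)$ with $|w|\le Mm$ and $\ip uw\le-c_1m$.
\end{lemma}

\begin{proof}
It suffices to construct the events for a single direction $u$ with $\ip uv\ge0$, with constants depending on $u$. Indeed, after halving $c_1$, the conclusion holds for all directions near $u$. Finitely many such neighbourhoods cover the closed hemisphere, and hence a slightly larger cap, and we intersect the corresponding events.

Fix $u$, and let $c_0>0$ be less than every non-zero value of $|\ip ux|$ with $x\in\NN$. We shall find random variables $\xi(y)\ge0$, translates of one another, with an exponential tail, such that $\xi(y)$ is a decreasing function of $A\cap(y+u^\perp)$ and the following holds.
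\begin{itemize}
\item[$(*)$] If $y\in K(V)$ and $\bar B(y,\xi(y))\subset V$, then $K(V)\cap\bar B(y,\xi(y))$ contains a site $y'$ with $\ip u{y'-y}\le-c_0$.
\end{itemize}
If $u$ is unstable, as it must be when $d=1$, then we take $\xi=\rho$. Otherwise let
\[
\U_u=\big\{X\cap u^\perp : X\in\U\text{ and }\ip ux\le0\text{ for all }x\in X\big\}.
\]
None of these sets is empty, because $u$ is stable.

Call $w\in\R^d$ \emph{generic} if $\ip wv>0$ and $\ip wx\ne0$ for all $x\in\NN$. Stability is locally constant near such a vector, so by the choice of $v$ its direction is unstable. If $w$ is generic, then so is $u+\eps w$ for small $\eps>0$. Thus some rule $X$ satisfies $\ip{u+\eps w}x<0$ for all $x\in X$. For small $\eps$ this means that $X\cap u^\perp\in\U_u$ and that $\ip wx<0$ for all $x\in X\cap u^\perp$.

Hence $\U_u$ is an update family on the lattice $\Lambda=\Z^d\cap u^\perp$, whose rank is between $1$ and $d-1$. Moreover, the projections of the generic vectors to the span of $\Lambda$ are unstable for $\U_u$, and they are dense in an open half-space of this span. So $\U_u$ is not subcritical.

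Run the $\U_u$-process from $A$, noting that it acts separately on each coset of $\Lambda$. Let $\tau_u(y)$ be the time at which it infects $y$, and set $\xi(y)=\rho\tau_u(y)$. This has an exponential tail, by the induction hypothesis and Lemma~\ref{le:tail}(ii). To check $(*)$, note that $y\notin A$. So some $X\in\U$ satisfies $\ip ux\le0$ for all $x\in X$, and $\tau_u(y+x)<\tau_u(y)$ for all $x\in X\cap u^\perp$. Choose $x\in X$ with $y+x\in K(V)$. If $\ip ux<0$ then we are done. Otherwise we continue from $y+x$, by induction on $\tau_u$.

Now we iterate $(*)$. Call $y_0,\dots,y_j$ a \emph{descent} if $|y_{i+1}-y_i|\le\xi(y_i)$ and $\ip u{y_{i+1}-y_i}\le-c_0$ for each $i<j$. Choose $a>0$ so small that
\[
\Gamma:=\sum_{x\in\Z^d}\E\big[e^{a\xi(0)}\mathbf 1\{\xi(0)\ge|x|\}\big]<\infty .
\]
For any fixed sequence along which $\ip u\cdot$ strictly decreases, the variables $\xi(y_i)$ depend on disjoint hyperplanes, and so are independent. Therefore the expected sum of $\exp\big(a\sum_{i\le j}\xi(y_i)\big)$ over all descents with $j$ steps from $y$ is at most $\Gamma^{j+1}$.

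Let $G(y,m)$ be the event that $\sum_{i\le j}\xi(y_i)\le Mm$ for every descent from $y$ with $j<m$ steps. This event is increasing. By Markov's inequality, it fails with probability at most $m\Gamma^me^{-aMm}$, which is at most $e^{-m}$ if $M$ is large. When it holds we may apply $(*)$ $m$ times in succession, and this gives the required site.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:local}]
Choose $\eps>0$ small, and then $R_0\ge1/\eps$ large. Call $z\in\Z^d$ a \emph{seed} if every site of $\bar B(z,R_0)$ is in $A$, and $G(y,\lfloor\eps|y-z|\rfloor)$ holds for every other site $y$. The second condition has probability at least $1/2$ if $R_0$ is large. By Harris's inequality, $z$ is a seed with positive probability, so by ergodicity a seed exists almost surely.

A seed produces a ball that drifts in the direction $v$ and slowly expands. Precisely, let $z$ be a seed and let $D_s=\bar B(z+sv,R_0+\delta s)$. We claim that
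\begin{equation}\label{eq:seed}
K(V)\cap D_{s_1}=\emptyset\qquad\text{whenever }\bar B(z,3s_1+2R_0)\subset V.
\end{equation}
Suppose not, and let $s\le s_1$ be minimal such that $D_s$ contains a site $y\in K(V)$. Then $s>0$ and $y\notin D_0$, and the interior of $D_s$ is disjoint from $K(V)$. Write $y=z+sv+Ru$, where $R=R_0+\delta s$ and $|u|=1$. The function $s'\mapsto|y-z-s'v|-R_0-\delta s'$ is positive for $0\le s'<s$ and vanishes at $s$. Differentiating, we get $\ip uv\ge-\delta$.

Let $m=\lfloor\eps|y-z|\rfloor$, so that $1\le m\le2\eps R/\delta$. Since $\eps$ is small, we have $Mm\le R$ and $M^2m<2c_1R$. In particular $\bar B(y,Mm)\subset V$. Lemma~\ref{le:descent} now gives a site $y+w\in K(V)$ with
\[
|Ru+w|^2\le R^2-2Rc_1m+M^2m^2<R^2 .
\]
This site is in the interior of $D_s$, a contradiction. So \eqref{eq:seed} holds.

Let $s_1=2L/\delta$. With probability tending to $1$ as $L\to\infty$, there is a seed within distance $L$ of $-s_1v$. For such a seed we have $B_L\subset D_{s_1}$, and \eqref{eq:seed} applies with $V=B_{L'}$, where $L'=10L/\delta$. Thus $\P_p(K(B_{L'})\cap B_L\ne\emptyset)\to0$. Finally, cover the sites of $B_{L'}$ by a bounded number of balls $B(y_i,L)$ centred at sites of $B_{L'}$. Since $K(B_{2L'})\subset K(B(y_i,L'))$ for each $i$, the union bound gives $\P_p(K(B_{2L'})\cap B_{L'}\ne\emptyset)\to0$.
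\end{proof}

\section{Possible generalizations and conjectures}\label{se:open}

\emph{Exact powers.} Theorems~\ref{th:main} and~\ref{th:ex} give $T\ge c\ell_n^{1/\kappa}$ with high probability for every non-trivial family. We have proved a matching upper bound, with no error in the exponent, in the cases listed in Theorems~\ref{th:plane} and~\ref{th:flat}, but not in general. We expect that, at least in the plane, there is never an error.

\begin{conjecture}
Every non-trivial update family in $\Z^2$ satisfies $\ex(t)=\Theta(t^\kappa)$.
\end{conjecture}

\emph{Higher dimensions.} Given non-trivial families $\U$ in $\Z^d$ and $\U'$ in $\Z^{d'}$, let $\U''$ consist of the rules $X\times\{0\}$ and $\{0\}\times X'$, with $X\in\U$ and $X'\in\U'$. Then
\[
\ex_{\U''}(t)\le\ex_\U(t)\ex_{\U'}(t)\le\ex_{\U''}(2t).
\]
For the first inequality, take a product of extremal sets. For the second, if $0\in H_{2t}$ then $\Z^d\times\{0\}$ contains $\ex_\U(t)$ sites of $H_t$, and the fibre over each of them contains $\ex_{\U'}(t)$ sites of $H_0$. So exponents add, and there are infinitely many of them in every dimension $d\ge2$. What is the closure of the set of exponents when $d=3$? In particular, does the gap $(\log_23,2)$ survive?

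\emph{Small densities.} For critical and supercritical families, it would be interesting to know how quickly $p_n$ may tend to zero before barriers cease to determine the percolation time. For the two-neighbour model in the plane, the answer is given in \cite{BBS}.

\begin{thebibliography}{99}
\bibitem{And} E.~D. Andjel, \emph{Characteristic exponents for two-dimensional bootstrap percolation}, Ann. Probab. \textbf{21} (1993), 926--935.
\bibitem{AMS} E.~D. Andjel, T.~S. Mountford and R.~H. Schonmann, \emph{Equivalence of exponential decay rates for bootstrap percolation like cellular automata}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{31} (1995), 13--25.
\bibitem{BBMS1} P. Balister, B. Bollob\'as, R. Morris and P. Smith, \emph{The critical length for growing a droplet}, arXiv:2203.13808.
\bibitem{BBMS2} P. Balister, B. Bollob\'as, R. Morris and P. Smith, \emph{Universality for monotone cellular automata}, arXiv:2203.13806.
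\bibitem{BBMS3} P. Balister, B. Bollob\'as, R. Morris and P. Smith, \emph{Subcritical monotone cellular automata}, Random Structures Algorithms \textbf{64} (2024), 38--61.
\bibitem{BBPS} P. Balister, B. Bollob\'as, M. Przykucki and P. Smith, \emph{Subcritical $\U$-bootstrap percolation models have non-trivial phase transitions}, Trans. Amer. Math. Soc. \textbf{368} (2016), 7385--7411.
\bibitem{BBS} P. Balister, B. Bollob\'as and P. Smith, \emph{The time of bootstrap percolation in two dimensions}, Probab. Theory Related Fields \textbf{166} (2016), 321--364.
\bibitem{BJ} C.~J. Bishop and P.~W. Jones, \emph{Wiggly sets and limit sets}, Ark. Mat. \textbf{35} (1997), 201--224.
\bibitem{BHSU} B. Bollob\'as, C. Holmgren, P. Smith and A.~J. Uzzell, \emph{The time of bootstrap percolation with dense initial sets}, Ann. Probab. \textbf{42} (2014), 1337--1373.
\bibitem{BSU} B. Bollob\'as, P. Smith and A.~J. Uzzell, \emph{Monotone cellular automata in a random environment}, Combin. Probab. Comput. \textbf{24} (2015), 687--722.
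\bibitem{BSUr} B. Bollob\'as, P. Smith and A.~J. Uzzell, \emph{The time of bootstrap percolation with dense initial sets for all thresholds}, Random Structures Algorithms \textbf{47} (2015), 1--29.
\bibitem{CLR} J. Chalupa, P.~L. Leath and G.~R. Reich, \emph{Bootstrap percolation on a Bethe lattice}, J. Phys. C \textbf{12} (1979), L31--L35.
\bibitem{CIL} M.~G. Crandall, H. Ishii and P.-L. Lions, \emph{User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. \textbf{27} (1992), 1--67.
\bibitem{Egg} H.~G. Eggleston, \emph{On closest packing by equilateral triangles}, Proc. Cambridge Philos. Soc. \textbf{49} (1953), 26--30.
\bibitem{vE} A.~C.~D. van Enter, \emph{Proof of Straley's argument for bootstrap percolation}, J. Stat. Phys. \textbf{48} (1987), 943--945.
\bibitem{FF} S. Felsner and M.~C. Francis, \emph{Contact representations of planar graphs with cubes}, Proc. 27th Symposium on Computational Geometry (2011), 315--320.
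\bibitem{Fur} H. Furstenberg, \emph{Ergodic fractal measures and dimension conservation}, Ergodic Theory Dynam. Systems \textbf{28} (2008), 405--422.
\bibitem{Har} I. Hartarsky, \emph{$\U$-bootstrap percolation: critical probability, exponential decay and applications}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{57} (2021), 1255--1280.
\bibitem{MN} S. Maio and D. Ntalampekos, \emph{On the Hausdorff dimension of the residual set of a packing by smooth curves}, arXiv:2010.15000.
\bibitem{Sch} R.~H. Schonmann, \emph{On the behavior of some cellular automata related to bootstrap percolation}, Ann. Probab. \textbf{20} (1992), 174--193.
\bibitem{Zhu} F. Zhu, \emph{The time of bootstrap percolation in high dimensions}, arXiv:2505.11410.
\end{thebibliography}

\end{document}
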